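\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{proposition}{\scshape Proposition}
\newtheorem{lemma}{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{definition}{\scshape Definition}
\newtheorem{remark}{\scshape Remark}
\newcommand{\p}{\partial}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent{\it #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{\bf Expanding solutions of the compressible Euler equations\\ and the sharp stability threshold for affine flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a finite mass of gas in $\R^d$, with pressure $p=\rho^\gamma$, bounded by a physical vacuum. For all $d\ge1$ and $\gamma>1$, we prove that every solution which expands linearly in all directions is globally stable, whatever the shape of its domain and however far it is from an affine motion. Such a solution exists for small densities whenever the free motion of the particles stays non-degenerate up to $t=\infty$, which extends Grassin's theorem to the physical vacuum. We also decide when the growth hypothesis in the affine stability theorem of Shkoller \& Sideris can be removed. If $(d-1)(\gamma-1)\le2$, every affine solution is stable. If $(d-1)(\gamma-1)>2$, almost every affine solution is stable, but some have arbitrarily small smooth perturbations which break down inside the gas in finite time.
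\end{abstract}

\section{Introduction}
The density $\rho$ and velocity $u$ of an isentropic ideal gas in $\R^d$ obey
\begin{equation}\label{euler}
\p_t\rho+\operatorname{div}(\rho u)=0\,,\qquad \rho(\p_tu+u\cdot\nabla u)+\nabla\rho^\gamma=0\,,\qquad \gamma>1\,.
\end{equation}
We are interested in the long-time behavior of a gas which fills a bounded region $\Omega(t)=\{\rho>0\}$ moving with the flow.

When the sound speed is smooth across $\p\Omega(t)$, Serre \cite{Se} obtained global solutions for small densities and nearly linear velocities. Grassin \cite{Gr} extended this to velocities whose gradient has its spectrum away from $(-\infty,0]$. The boundary of these solutions does not accelerate. An accelerating boundary requires the {\it physical vacuum} condition, under which $\rho^{\gamma-1}$ vanishes like the distance to $\p\Omega(t)$. The local theory in that case is due to Coutand \& Shkoller \cite{CS}, Jang \& Masmoudi \cite{JM}, and Ifrim \& Tataru \cite{IT}.

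Sideris \cite{Si17} constructed a family of global physical vacuum solutions with affine flow map $A(t)x$. Their stability in three dimensions was proved by Had\v{z}i\'c \& Jang \cite{HJ} for $\gamma\le\frac53$. Shkoller \& Sideris \cite{SS} treated all $\gamma>1$ and $d\le3$, under the hypothesis that $\det A(t)$ grows like $t^d$. Later, Parmeshwar, Had\v{z}i\'c, \& Jang \cite{PHJ} allowed general small densities on a ball, with velocity close to $u_0(x)=x$. See also \cite{RHJ} for variable entropy and \cite{DHL} for spherically symmetric relativistic flows. In \cite{HJ,SS,PHJ}, the domain is nearly an ellipsoid and the velocity is nearly linear.

This paper has two aims. The first is to remove both of these restrictions. The second is to determine whether the hypothesis on $\det A(t)$ in \cite{SS} is needed.

\subsection{The physical vacuum problem in Lagrangian variables}
Let $\Omega\subset\R^d$ be bounded, open and connected, with smooth boundary, and set
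$$\alpha=\frac1{\gamma-1}\,,\qquad \beta=d(\gamma-1)\,.$$
A {\it weight} is a function $w\in C^\infty(\overline\Omega)$ with $w>0$ in $\Omega$, and with $w=0$ and $\nabla w\ne0$ on $\p\Omega$. An {\it embedding} is a smooth map $\eta:\overline\Omega\to\R^d$ with $J=\det\nabla\eta>0$ and
$$\kappa(\eta):=\inf_{x\ne y}\frac{|\eta(x)-\eta(y)|}{|x-y|}>0\,.$$
We describe the gas by a family of embeddings $\eta(t)$, through $u\circ\eta=\eta_t$ and $\rho\circ\eta=w^\alpha/J$. The free-boundary problem for \eqref{euler} is then
\begin{equation}\label{lag}
\eta_{tt}+G_w(\eta)=0\,,\qquad (\eta,\eta_t)|_{t=0}=(\eta_0,\eta_1)\,,
\end{equation}
where, with $(\nabla\eta)^i_k=\p_k\eta^i$ and summation over repeated indices,
$$G_w(\eta)_i=w^{-\alpha}\p_k\big(w^{\alpha+1}T^k_i(\nabla\eta)\big)\,,\qquad T(F)=(\det F)^{-1/\alpha}F^{-1}\,.$$
The Piola identity gives
\begin{equation}\label{grad}
(\nabla\eta)^TG_w(\eta)=(1+\alpha)\nabla\big(wJ^{-1/\alpha}\big)\,.
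\end{equation}
By {\it data} we mean a triple $(w,\eta_0,\eta_1)$ consisting of a weight, an embedding, and a smooth vector field. Varying the triple varies the initial density, domain and velocity. Solutions are smooth up to $\p\Omega$ unless we say otherwise.

\subsection{Expanding solutions}
\begin{definition}
A solution of \eqref{lag} on $[0,\infty)$ is {\it expanding} if $\eta(t)/(1+t)$ is bounded in $C^3(\overline\Omega)$ and $\inf_{t\ge0}\kappa\big(\eta(t)/(1+t)\big)>0$.
\end{definition}

Such solutions are best viewed in the variables
$$\tau=\frac t{1+t}\in[0,1)\,,\qquad \zeta(\tau)=\frac{\eta(t)}{1+t}\,,\qquad v=\zeta_\tau\,.$$
We have $\eta_t=\zeta+(1-\tau)v$ and $\eta_{tt}=(1-\tau)^3\zeta_{\tau\tau}$. Moreover $G_w(\lambda\zeta)=\lambda^{-1-\beta}G_w(\zeta)$ and $G_{\delta w}=\delta G_w$. Hence \eqref{lag} with weight $\delta w$, $0<\delta\le1$, is equivalent to
\begin{equation}\label{main}
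\zeta_{\tau\tau}+\mu\,G_w(\zeta)=0\,,\qquad \mu(\tau)=\delta(1-\tau)^{\beta-2}\,,\qquad(\zeta,v)|_{\tau=0}=(\eta_0,\eta_1-\eta_0)\,.
\end{equation}
For every $\gamma>1$, both $\sqrt\mu$ and
\begin{equation}\label{m}
m(\tau):=\exp\Big(\frac12\int_0^\tau(\mu'/\mu)_+\Big)=\max\big\{1,(1-\tau)^{\beta/2-1}\big\}
\end{equation}
are integrable on $[0,1)$, uniformly in $\delta$.

\subsection{Affine solutions}
Let $\Omega$ be the unit ball $B$ and let $w=\frac{\gamma-1}{2\gamma}(1-|x|^2)$. Then $\eta=A(t)x$ solves \eqref{lag} exactly when
\begin{equation}\label{ode}
A''=hA^{-T}\,,\qquad h:=(\det A)^{1-\gamma}\,.
\end{equation}
The energy $\frac12|A'|^2+\alpha h$ is conserved, so solutions with $\det A(0)>0$ exist for all $t\in\R$. For $d=3$, Sideris \cite{Si17} showed that the limit $A_1$ below has full rank when $\gamma<2$, and he constructed degenerate limits when $\gamma>2$. We need a version of these facts which covers all dimensions and the endpoint.

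\begin{lemma}\label{lem:ode}
For each solution of \eqref{ode}, the limit $A_1=\lim_{t\to\infty}A(t)/t$ exists, and $A(t)x$ is expanding if and only if $\det A_1\ne0$. Furthermore:
\begin{enumerate}
\item[(a)] Suppose $\rank A_1=r<d$. Then $|A(t)^T\nu|$ is decreasing for each unit vector $\nu\in\ker A_1^T$, and $r(\gamma-1)>2$. If also $A^{-1}$ is bounded on $[0,\infty)$, then
\begin{equation}\label{horizon}
\int_0^\infty\sqrt{h}\,|A^{-1}|\,dt<\infty\,.
\end{equation}
\item[(b)] If $(d-1)(\gamma-1)>2$, there are solutions with $\rank A_1=d-1$ and $A^{-1}$ bounded on $[0,\infty)$.
\item[(c)] The initial values $(A(0),A'(0))$ for which $\det A_1=0$ form a Lebesgue null set.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $\BB(\tau)=A(t)/(1+t)$ solves $\BB''=\mu(\det\BB)^{1-\gamma}\BB^{-T}$, with $\delta=1$. The quantity $e=\frac12|\BB'|^2+\alpha\mu(\det\BB)^{1-\gamma}$ satisfies $e'\le(\mu'/\mu)_+e$, so $|\BB'|\le\sqrt{2e(0)}\,m$. Thus $\BB(\tau)$ converges as $\tau\to1$, and the first sentence follows.

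(a) Let $g=|A^T\nu|$. Since $A''A^T=h\operatorname{Id}$,
$$\tfrac12(g^2)''=|A'^T\nu|^2+h\,,\qquad\text{and hence}\qquad gg''\ge h>0\,.$$
A strictly convex function which is $o(t)$ is decreasing, so $g$ is decreasing. Integration by parts then gives
$$2\int_0^\infty t\,h\,dt\le\int_0^\infty t\,(g^2)''\,dt\le g(0)^2\,.$$
Take an orthonormal basis $\nu_1,\dots,\nu_d$ with $d-r$ of its members in $\ker A_1^T$. By Hadamard's inequality, $\det A\le\prod_i|A^T\nu_i|\lesssim(1+t)^r$. Thus $h\gtrsim(1+t)^{-r(\gamma-1)}$, and so $r(\gamma-1)>2$.

Next, $r$ of the singular values of $A$ are comparable to $1+t$. If the others are bounded below, then $\sqrt h\lesssim(1+t)^{-r(\gamma-1)/2}$, and \eqref{horizon} follows.

(b) Let $A_\infty(t)=\operatorname{Diag}[t,\dots,t,1]$ and $\Phi(A)=(\det A)^{1-\gamma}A^{-T}$. For $t\ge1$ and $|Y|\le\frac12$, the inverse of $A_\infty+Y$ is bounded and its determinant is comparable to $t^{d-1}$. Therefore $\Phi$ and $\Phi'$ are $O(t^{-(d-1)(\gamma-1)})$ at $A_\infty+Y$. For large $t_0$, the map
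$$Y\mapsto\int_t^\infty(s-t)\,\Phi\big(A_\infty(s)+Y(s)\big)\,ds$$
is a contraction on the set of continuous $Y$ on $[t_0,\infty)$ with $|Y|\le\frac12$. Its fixed point gives the solution $A=A_\infty+Y$, which we continue backward to $t=0$.

(c) Consider the initial values with $\det A_1=0$ and $|\BB(0)|+e(0)\le L$. By (a) we may assume $\beta>2$, so that $m=1$. At time $\tau$ these solutions lie in the set
$$\{(\BB,\BB'):\ |\BB|+|\BB'|\le C_L\,,\ |\det\BB|\le C_L(1-\tau)\}\,,$$
whose measure tends to $0$ as $\tau\to1$. The flow is Hamiltonian and so preserves Lebesgue measure, which proves (c).
\end{proof}

\subsection{Main results}
We measure data by a weighted Sobolev quantity $\NN_N$ of order $N$, defined in \eqref{data}. It is bounded on a $C^{N+3}$ neighborhood of any given data.

\begin{theorem}[Expanding solutions are stable]\label{thm1}
Let $d\ge1$ and $\gamma>1$, and let $N>\alpha+d+3$ be an integer. Let $\bar\eta$ be an expanding solution with data $(\bar w,\bar\eta_0,\bar\eta_1)$. For all $M,\eps>0$ there is $\eps'>0$ such that, whenever
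$$\NN_N(w,\eta_0,\eta_1)\le M\quad\text{and}\quad\|w-\bar w\|_{L^\infty}+\|\eta_0-\bar\eta_0\|_{L^\infty}+\|\eta_1-\bar\eta_1\|_{L^\infty}\le\eps'\,,$$
the solution of \eqref{lag} is global and expanding, and
$$\sup_{t\ge0}\Big(\frac{\|\eta-\bar\eta\|_{C^1}}{1+t}+\|\eta_t-\bar\eta_t\|_{C^1}\Big)\le\eps\,.$$
Moreover, for every expanding solution there is an embedding $V$ such that, for all $k$,
\begin{equation}\label{rate}
\Big\|\frac{\eta}{1+t}-V\Big\|_{C^k}+\|\eta_t-V\|_{C^k}\le C_k(1+t)^{-\min\{\beta,1\}}\,,
\end{equation}
with an additional factor $\log(2+t)$ when $\beta=1$.
\end{theorem}

\begin{theorem}[Large non-affine solutions]\label{thm2}
Let $d\ge1$ and $\gamma>1$, let $w$ be any weight on $\Omega$, and let $u_0\in C^\infty(\overline\Omega;\R^d)$. Suppose that
\begin{equation}\label{free}
x\mapsto(1-\tau)x+\tau u_0(x)\quad\text{is an embedding for each }\tau\in[0,1]\,.
\end{equation}
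For all small $\delta>0$, the solution with initial domain $\Omega$, density $(\delta w)^\alpha$ and velocity $u_0$ is global and expanding. As $\delta\to0$, $\sup_{t\ge0}(1+t)^{-1}\|\eta-x-tu_0\|_{C^1}\to0$.
\end{theorem}

Condition \eqref{free} holds for every strongly monotone $u_0$, such as the gradient of a uniformly convex function on $\R^d$ plus a rigid rotation of any speed. It also holds under the assumption of \cite{Gr} that $\nabla u_0$ is bounded on $\R^d$ with spectrum at positive distance from $(-\infty,0]$. Indeed, $(1-\tau)\operatorname{Id}+\tau\nabla u_0$ then has a bounded inverse, and Hadamard's global inverse function theorem applies. The domain may have handles or cavities.

We call an affine solution {\it stable} if the following form of the conclusion of \cite{SS} holds. For each $\eps>0$, all data in some $C^\infty$ neighborhood of the affine data produce global solutions with $\sup_{t\ge0}\|A(t)^{-1}\eta(t)-x\|_{C^1}\le\eps$.

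\begin{theorem}[The threshold for affine solutions]\label{thm3}
Let $d\ge1$ and $\gamma>1$.
\begin{enumerate}
\item[(i)] An affine solution is stable if and only if $\det A_1\ne0$. The corresponding initial values form an open set of full measure.
\item[(ii)] If $(d-1)(\gamma-1)\le2$, every affine solution is stable.
\item[(iii)] If $(d-1)(\gamma-1)>2$, there are affine solutions with $\det A_1=0$ which satisfy \eqref{horizon}. The data of each such solution is a $C^\infty$ limit of data whose solutions have finite lifespan.
\end{enumerate}
\end{theorem}

Thus small perturbations of {\it all} affine solutions exist globally precisely when $\gamma\le2$ for $d=3$, when $\gamma\le3$ for $d=2$, and for every $\gamma$ when $d=1$. The shallow water exponent $\gamma=2$ is included for $d\le3$. For $d=3$ and $\gamma<2$, part (ii) can also be obtained by combining \cite{SS} with \cite{Si17}.

\begin{remark}
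Smoothness of the data is used only qualitatively, since $\eps'$ depends on the perturbation only through $M$. For $d=3$ our condition reads $N>\frac{6\gamma-5}{\gamma-1}$, so the number of derivatives is no larger than in \cite{SS}. We do not claim that it is optimal.
\end{remark}

\begin{remark}
By Lemma \ref{lem:ode}(a), part (iii) covers every solution with $\det A_1=0$ whose shortest axis stays bounded away from zero. A solution with $\det A_1=0$ that violates \eqref{horizon} is unstable by (i). We have not determined whether it, too, is a limit of solutions with finite lifespan.
\end{remark}

\subsection{Outline}
Section \ref{sec2} collects the weighted inequalities and the local theory. Section \ref{sec3} contains an energy estimate for \eqref{main} which is linear in the highest norm and requires no smallness. Theorems \ref{thm1} and \ref{thm2} are deduced from it in Section \ref{sec4}, and Theorem \ref{thm3} is proved in Section \ref{sec5}.

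Several ingredients are borrowed. The change of variables in \eqref{main} is an exact symmetry when $\beta=2$, and Serre \cite{Se} used it for smooth sound speeds. The weight that increases with each normal derivative comes from \cite{JM}, and the div--curl structure of the energy from \cite{CLS,CS,JM}. Letting the top spatial norm grow when $\beta>2$ is the device of \cite{SS}, and the small parameter $\delta$ appears in \cite{PHJ}. Our breakdown argument pairs finite propagation speed with an averaged quantity, as in Sideris \cite{Si85}.

\section{Notation, weighted inequalities, and local theory}\label{sec2}
\subsection{Notation}
Fix a weight $\dd$ on $\Omega$. Any other weight has the form $w=b\,\dd$, with $b$ smooth and positive on $\overline\Omega$. Subscripts on $\dd$, $w$ and $b$ denote partial derivatives. The letter $Z$ stands for any of the tangential vector fields
$$\dd\,\p_k\,,\qquad \dd_i\p_k-\dd_k\p_i\,.$$
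In each case $Z\dd$ is a smooth multiple of $\dd$.

A {\it word} $W$ is a composition, in any order, of the fields $Z$ and the Cartesian derivatives $\p_k$. We write $|W|$ for its length and $j(W)$ for its number of Cartesian letters, and we set
$$|f|_l=\sum_{|W|\le l}\dd^{j(W)/2}|Wf|\,,\qquad \|f\|_{l,a}=\big\|\dd^{a/2}|f|_l\big\|_{L^2(\Omega)}\,,\qquad [f]_l=\sup_\Omega|f|_l\,,$$
$$\|f\|_*=\|f\|_{L^\infty}+[\nabla f]_1\,.$$
Note that $\|\nabla f\|_{l-1,a+1}\lesssim\|f\|_{l,a}$. Since $[Z,\p_k]$ is a smooth combination of Cartesian derivatives, induction on $|W|$ gives
\begin{equation}\label{comm}
W\p_kf-\p_kWf=\sum c\;W'\p_{k'}f\,,\qquad |W'|<|W|\,,\quad j(W')\le j(W)\,,
\end{equation}
with smooth coefficients $c$. With the vorticity matrix $\omega=(\nabla\eta_0)^T\nabla\eta_1-(\nabla\eta_1)^T\nabla\eta_0$, we define
\begin{equation}\label{data}
\NN_N=\|b\|_{C^{N+2}}+\|1/b\|_{L^\infty}+\|\eta_0\|_{N,\alpha}+\|\nabla\eta_0\|_{N,\alpha+1}+\|\eta_1\|_{N,\alpha}+\|\omega\|_{N,\alpha+1}\,.
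\end{equation}

\subsection{Weighted inequalities}
Hardy's inequality \cite{Ku} states that, for $a>-1$ and $1<p<\infty$,
\begin{equation}\label{hardy}
\int_\Omega\dd^a|g|^p\lesssim\int_\Omega\dd^{a+p}\big(|g|^p+|\nabla g|^p\big)\,.
\end{equation}
Taking $g=Wf$ and $p=2$, we obtain
\begin{equation}\label{hardy2}
\|f\|_{l-1,\alpha}\lesssim\|f\|_{l,\alpha+1}\,.
\end{equation}

\begin{lemma}[Embedding]\label{lem:emb}
Let $N>\alpha+d+3$. For every $\eps>0$,
$$\|f\|_*\le\eps\|f\|_{N,\alpha}+C_\eps\|f\|_{0,\alpha}\,.$$
Also, $\|f\|_{C^k}\lesssim\|f\|_{N+2k,\alpha}$ for all $k\ge0$.
\end{lemma}

\begin{proof}
For small $\ell>0$, each $x\in\Omega$ is the vertex of a cone $\Gamma\subset\Omega$, of height $\ell$ and fixed aperture, on which $\dd(y)\gtrsim\dd(x)+|x-y|$. Let $g=W\p_kf$ with $|W|\le1$ and $j=j(W)$, or let $g=f$ and $j=0$. Put $n=N-2$. Sobolev's integral representation \cite[\S1.1.10]{Maz} gives
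$$|g(x)|\le\Big|\int\varphi g\Big|+C\int_\Gamma|x-y|^{n-d}|\nabla^ng(y)|\,dy\,,$$
where $\varphi$ is a test function supported in $\{\dd\gtrsim\ell\}$, with bounds depending only on $\ell$.

After integration by parts, the first term is at most $C_\ell\|f\|_{0,\alpha}$. By Cauchy--Schwarz, $\dd(x)^{j/2}$ times the second term is bounded by a constant times
$$\Big(\int_\Gamma|x-y|^{n-2d-\alpha-1}dy\Big)^{1/2}\Big(\int_\Omega\dd^{\alpha+1+j+n}|\nabla^ng|^2\Big)^{1/2}\lesssim\ell^{(N-\alpha-d-3)/2}\|f\|_{N,\alpha}\,.$$
Choosing $\ell$ small proves the first inequality. The second follows by iterating $\|\nabla f\|_{l-2,\alpha}\lesssim\|f\|_{l,\alpha}$, which is a consequence of \eqref{hardy2}.
\end{proof}

\begin{lemma}[Products]\label{lem:prod}
Let $a>0$ and $n\ge1$, and let $i_q,k_q\ge0$ be integers with $\sum_qk_q\le n$. Then
$$\Big\|\dd^{a/2}\prod_q|f_q|_{i_q+k_q}\Big\|_{L^2}\lesssim\sum_q\|f_q\|_{i_q+n,a}\prod_{q'\ne q}[f_{q'}]_{i_{q'}}\,.$$
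\end{lemma}

\begin{proof}
Fix a scalar function $f$ and an integer $i\ge0$. For $0\le k\le n$, let $X_k$ be the norm of $|f|_{i+k}$ in $L^{p_k}(\dd^adx)$, where $p_k=2n/k$. We claim that
\begin{equation}\label{logconvex}
X_k^2\lesssim X_{k-1}X_{k+1}\qquad\text{for }1\le k\le n-1\,.
\end{equation}
Write $l=i+k$ and $p=p_k>2$. Let $g=Wf$ with $|W|\le l$, and put $j=j(W)$ and $\hat g=\dd^{j/2}|g|$. It is enough to bound $\hat g$.

If $|W|<l$, then $\hat g^2\le|f|_{l-1}|f|_{l+1}$, and H\"older's inequality applies. Otherwise $g=LW'f$ for a single letter $L$. We integrate by parts in
$$\int_\Omega\dd^a\hat g^p=\int_\Omega\dd^{a+jp/2}|g|^{p-2}g\;LW'f\,.$$
There is no boundary term, and we find that
$$\int_\Omega\dd^a\hat g^p\lesssim\int_\Omega\dd^a\,\hat g^{p-2}\,|f|_{l-1}\big(|f|_{l+1}+g_1\big)\,.$$
Here $g_1=0$ if $L$ is tangential, and $g_1=\dd^{(j-1)/2}|g|$ if $L$ is Cartesian. In the second case $j\ge1$, so \eqref{hardy} bounds $g_1$ in $L^{p_{k+1}}(\dd^adx)$ by $CX_{k+1}$. Since $1/p_{k-1}+1/p_{k+1}=2/p$, H\"older's inequality yields \eqref{logconvex}.

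It follows from \eqref{logconvex} that $X_k\lesssim X_0^{1-k/n}X_n^{k/n}$. To finish, increase the $k_q$ until their sum is $n$. Then use H\"older's inequality, this bound for each factor, and the inequality of arithmetic and geometric means.
\end{proof}

\subsection{Local theory}
Let $\mathsf r=(1+\alpha)\rho^{\gamma-1}$ and
$$\mathsf B=\|\nabla u\|_{L^\infty}+\sup_{y,y'\in\Omega(t)}\frac{|\nabla\mathsf r(y)-\nabla\mathsf r(y')|}{\mathsf r(y)^{1/2}+\mathsf r(y')^{1/2}+|y-y'|^{1/2}}\,.$$
For all $d$ and $\gamma$, Ifrim \& Tataru \cite[Theorems 1, 2 and 4]{IT} prove three facts about the physical vacuum problem. Solutions with $u\in C^1_x$ and $\mathsf B$ bounded are unique. The problem is locally well-posed in weighted Sobolev spaces of every sufficiently high order. A solution continues in each of these spaces as long as $\|\nabla\mathsf r\|_{L^\infty}+\|u\|_{\dot C^{1/2}}$ is bounded, $\mathsf B$ is integrable in time, and the boundary stays away from self-contact.

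In our variables,
$$(\nabla\mathsf r)\circ\eta=(1+\alpha)(\nabla\eta)^{-T}\big(J^{-1/\alpha}\nabla w+w\nabla J^{-1/\alpha}\big)\,.$$
A bound on $[\nabla\eta]_1+\kappa(\eta)^{-1}$ gives $|\nabla^2\eta|\lesssim\dd^{-1/2}$. The first term on the right is then bounded in $C^{1/2}$, and the second is $O(\dd^{1/2})$. Self-contact is excluded by the bound on $\kappa^{-1}$. The results just quoted therefore give the following.

\begin{proposition}[\cite{IT}]\label{prop:loc}
All data produce a smooth solution of \eqref{lag} on a maximal interval $[0,t_+)$. If $t_+<\infty$, then $[\nabla\eta]_1+\|\nabla\eta_t\|_{L^\infty}+\kappa(\eta)^{-1}$ is unbounded on $[0,t_+)$. The solution is unique among possibly non-smooth solutions for which $\eta_t\in C^1(\overline\Omega)$ and this quantity is locally bounded in time.
\end{proposition}

\section{Energy estimates}\label{sec3}
For a family of embeddings $\zeta$ on an interval $[0,\tau_1)\subset[0,1)$, we define the control quantity
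$$\KK(\zeta)=\sup_{\tau<\tau_1}\big([\nabla\zeta]_1+\kappa(\zeta)^{-1}\big)+\int_0^{\tau_1}\|\nabla v\|_{L^\infty}\,d\tau\,.$$

\begin{proposition}\label{prop:en}
Let $N>\alpha+d+3$ and $0<\delta\le1$. Let $\zeta$ solve \eqref{main} on $[0,\tau_1)$, with $\KK(\zeta)\le K$ and $\NN_N(w,\eta_0,\eta_1)\le M$. Then
\begin{equation}\label{bound}
\|v(\tau)\|_{N,\alpha}\le C\,m(\tau)\quad\text{and}\quad\|\zeta(\tau)\|_{N,\alpha}\le C\qquad\text{for }0\le\tau<\tau_1\,,
\end{equation}
where $C$ depends only on $\Omega$, $\gamma$, $N$, $K$ and $M$.
\end{proposition}

\begin{proof}
Implied constants depend only on the parameters just listed. Put
$$F=\nabla\zeta\,,\qquad Y=1+\|F\|_{N,\alpha+1}\,.$$
The values of $F$ lie in a compact subset of $\mathrm{GL}^+(d)$, on which all derivatives of $T$ are bounded. For a matrix field $X$, let
$$(P_aX)_i=w^{-a}\p_k(w^{a+1}X^k_i)=w\,\p_kX^k_i+(a+1)w_kX^k_i\,,$$
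so that $G_w(\zeta)=P_\alpha T(F)$. In Steps 1--3, $W$ is a word with $1\le|W|\le N$, and we write $j=j(W)$ and $\theta=W\zeta$.

\step{Step 1. Commuting a word with $P_\alpha$.}
Direct computation, with the index $i$ suppressed, gives
\begin{align*}
\p_nP_aX&=P_{a+1}\p_nX+(w_n\p_k-w_k\p_n)X^k+(a+1)w_{nk}X^k\,,\\
ZP_aX&=P_aZX+(Zw)\p_kX^k+w[Z,\p_k]X^k+(a+1)(Zw_k)X^k\,.
\end{align*}
Now $w_n\p_k-w_k\p_n=b(\dd_n\p_k-\dd_k\p_n)+b_n\dd\,\p_k-b_k\dd\,\p_n$ is a combination of the fields $Z$, and $Zw$ is a smooth multiple of $\dd$. We move the letters of $W$ through the operator one at a time. This expresses $WP_\alpha X-P_{\alpha+j}WX$ as a sum of terms
\begin{alignat*}{2}
&W_1(c\,Z'W_2X)\ \text{ and }\ W_1(c\,W_2X)\,,&\qquad&\text{where }W=W_1\p_nW_2\,,\\
&W_1(c\,\dd\,\p_kW_2X)\ \text{ and }\ W_1(c\,W_2X)\,,&&\text{where }W=W_1ZW_2\,.
\end{alignat*}
Here $Z'$ is tangential, and the coefficients $c$ are bounded in $C^N$. We expand each term by the product rule.

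In the first line, $X$ receives at most $N$ letters, of which at most $j-1$ are Cartesian. In the last term of the second line, $X$ receives at most $N-1$ letters, of which at most $j$ are Cartesian. The same is true for the remaining term if a Cartesian letter falls on $c\,\dd$. If none does, the coefficient remains $O(\dd)$, and $X$ receives at most $N$ letters, of which at most $j+1$ are Cartesian. Altogether,
\begin{equation}\label{e1}
\dd^{j/2}\big|WP_\alpha X-P_{\alpha+j}WX\big|\lesssim\dd^{1/2}|X|_N+|X|_{N-1}\,.
\end{equation}
By \eqref{hardy2}, the norm of the right side in $L^2(\dd^\alpha dx)$ is at most $C\|X\|_{N,\alpha+1}$.

\step{Step 2. The differentiated equation.}
Let $\Pi_n$ be the sum of all products $|F|_{l_1}\cdots|F|_{l_p}$ with $p\ge2$, $l_q\ge1$ and $\sum l_q\le n$. In each such product, $\sum(l_q-1)\le n-2$. Lemma \ref{lem:prod} with all $i_q=1$, together with \eqref{hardy2}, therefore gives
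\begin{equation}\label{e2}
\|\dd^{(\alpha+1)/2}\Pi_{N+1}\|_{L^2}\lesssim Y\,,\qquad\|\dd^{\alpha/2}\Pi_N\|_{L^2}\lesssim\|F\|_{N-1,\alpha}\lesssim Y\,.
\end{equation}
By the chain rule, $|T(F)|_N\lesssim1+|F|_N+\Pi_N$, and so $\|T(F)\|_{N,\alpha+1}\lesssim Y$.

Set $S=WT(F)-T'(F)\nabla\theta$. By the chain rule and \eqref{comm}, $S$ is a sum of terms of two kinds. The first kind is $T'(F)\,c\,W'F$, with $W'$ as in \eqref{comm}. The second is $T^{(p)}(F)(W_1F,\dots,W_pF)$, where $p\ge2$ and the $W_q$ partition $W$ into nonempty subwords. Hence
$$\dd^{j/2}|S|\lesssim|F|_{N-1}+\Pi_N\,,\qquad\dd^{(j+1)/2}|\nabla S|\lesssim|F|_N+\Pi_{N+1}\,.$$
Also $|P_{\alpha+j}S|\lesssim\dd|\nabla S|+|S|$. We apply $W$ to \eqref{main} and use \eqref{e1} and \eqref{e2} to obtain
\begin{equation}\label{e3}
\theta_{\tau\tau}+\mu P_{\alpha+j}\big[T'(F)\nabla\theta\big]=\mu R_W\,,\qquad\|\dd^{(\alpha+j)/2}R_W\|_{L^2}\lesssim Y\,.
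\end{equation}

\step{Step 3. Curl estimates.}
By \eqref{grad}, $F^Tv_\tau$ is a gradient, and so $F^T\nabla v_\tau$ is symmetric. This gives Cauchy's invariant
$$F^T\nabla v-(\nabla v)^TF=\omega\qquad\text{for all }\tau\,.$$
Let $C_W=F^T\nabla\theta-(\nabla\theta)^TF$. Then
$$\p_\tau C_W=F^T\nabla Wv-(\nabla Wv)^TF+(\nabla v)^T\nabla\theta-(\nabla\theta)^T\nabla v\,.$$
We compare the first two terms with the result of applying $W$ to Cauchy's invariant. Using \eqref{comm}, we find that
$$\dd^{j/2}|\p_\tau C_W|\lesssim|\omega|_N+|\nabla v|_{N-1}+\sum_{l\ge1,\ l+l'\le N}|F|_l\,|\nabla v|_{l'}\,.$$
We apply Lemma \ref{lem:prod} with $n=N-1$, taking $i=1$ for $F$ and $i=0$ for $\nabla v$. Since $\|\nabla v\|_{N-1,\alpha+1}\lesssim\|v\|_{N,\alpha}$,
\begin{equation}\label{e4}
\|\dd^{(\alpha+j+1)/2}\p_\tau C_W\|_{L^2}\lesssim1+\|v\|_{N,\alpha}+\|\nabla v\|_{L^\infty}Y\,.
\end{equation}

\step{Step 4. The energy.}
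The bilinear form
$$Q(H,H'):=-\tr\big((T'(F)H)\,H'\big)=(\det F)^{-1/\alpha}\Big[\tfrac1\alpha\tr(F^{-1}H)\tr(F^{-1}H')+\tr(F^{-1}HF^{-1}H')\Big]$$
is symmetric. With $U=HF^{-1}$, we have
$$\tr(F^{-1}HF^{-1}H)=|U|^2-\tfrac12|U-U^T|^2\,,\qquad F^T(U-U^T)F=F^TH-H^TF\,.$$
Hence, for a large constant $\Lambda$ depending on $K$, the expression $Q(H,H)+\Lambda|F^TH-H^TF|^2$ is comparable to $|H|^2$. We define
$$E=\sum_{|W|\le N}\int_\Omega w^{\alpha+j(W)}|Wv|^2+\mu\Big(1+\sum_{1\le|W|\le N}\int_\Omega w^{\alpha+j(W)+1}\big[Q(\nabla W\zeta,\nabla W\zeta)+\Lambda|C_W|^2\big]\Big)\,.$$
By \eqref{comm} and induction on the length of the words, $E$ is comparable to $\|v\|_{N,\alpha}^2+\mu Y^2$. In particular, $E(0)\lesssim1$.

\step{Step 5. The energy inequality.}
We multiply \eqref{e3} by $w^{\alpha+j}\theta_\tau$ and integrate by parts. No boundary term appears, and
$$\frac d{d\tau}\int_\Omega w^{\alpha+j}|\theta_\tau|^2+\mu\frac d{d\tau}\int_\Omega w^{\alpha+j+1}Q(\nabla\theta,\nabla\theta)\lesssim\mu Y\|v\|_{N,\alpha}+\mu\|\nabla v\|_{L^\infty}Y^2\,.$$
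The last term comes from differentiating the coefficients of $Q$. For the empty word, $|G_w(\zeta)|\lesssim1$ shows that $\frac d{d\tau}\int w^\alpha|v|^2\lesssim\mu\|v\|_{N,\alpha}$. By \eqref{e4},
$$\mu\frac d{d\tau}\int_\Omega w^{\alpha+j+1}|C_W|^2\lesssim\mu Y\big(1+\|v\|_{N,\alpha}+\|\nabla v\|_{L^\infty}Y\big)\,.$$
We sum these bounds and use $\mu Y\lesssim\sqrt{\mu E}$, arriving at
$$E'\le\Big((\mu'/\mu)_++C\sqrt\mu+C\|\nabla v\|_{L^\infty}\Big)E+C\sqrt\mu\,.$$
We have $\int_0^1\sqrt\mu\le2/\beta$ and $\int_0^{\tau_1}\|\nabla v\|_{L^\infty}\le K$. Gronwall's inequality and \eqref{m} give $E\lesssim m^2$, which is the first bound in \eqref{bound}. The second follows by integrating in $\tau$.
\end{proof}

\section{Global existence and stability of expanding solutions}\label{sec4}
\subsection{A criterion for expansion}
\begin{lemma}\label{lem:exp}
A solution of \eqref{main} on $[0,1)$ corresponds to an expanding solution if and only if $\KK(\zeta)<\infty$. In that case \eqref{rate} holds.
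\end{lemma}

\begin{proof}
If the solution is expanding, then $G_w(\zeta)$ is bounded in $C^1$. Hence $\|\nabla v\|_{L^\infty}\lesssim1+\int_0^\tau\mu$. This is integrable on $[0,1)$ because $\int_0^1(1-\tau)\mu\,d\tau\le1/\beta$, and so $\KK(\zeta)<\infty$.

Conversely, let $\KK(\zeta)<\infty$. Proposition \ref{prop:en} applies for every large $N$, so $\zeta$ is bounded in every $C^k$ by Lemma \ref{lem:emb}. Thus the solution is expanding. Equation \eqref{main} now gives $\|v\|_{C^k}\lesssim1+\int_0^\tau\mu$ for every $k$. Therefore $\zeta$ converges in $C^\infty$, as $\tau\to1$, to a map $V$ with $\kappa(V)>0$. Integrating the bound for $v$ over $[\tau,1)$ and using $\eta_t=\zeta+(1-\tau)v$ gives \eqref{rate}.
\end{proof}

\subsection{Continuous dependence up to $\tau=1$}
In the next statement we allow $\delta=0$ in \eqref{main}, in which case the solution is a linear function of $\tau$.

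\begin{proposition}\label{prop:cont}
Let $N>\alpha+d+3$, $\bar\delta\in[0,1]$ and $\bar\tau\in(0,1]$. Let $\bar\zeta$ solve \eqref{main} on $[0,\bar\tau)$, with parameter $\bar\delta$ and with $\KK(\bar\zeta)<\infty$. Consider parameters $\delta_n\in(0,1]$ converging to $\bar\delta$, and data with $\NN_N\le M$ converging uniformly to the data of $\bar\zeta$.

For large $n$, the corresponding solutions $\zeta_n$ exist on $[0,\bar\tau)$, and $\KK(\zeta_n)$ is bounded independently of $n$. Moreover, $\|\zeta_n-\bar\zeta\|_*\to0$ uniformly on $[0,\bar\tau)$, and $\|v_n-\bar v\|_*\to0$ uniformly on compact subintervals.
\end{proposition}

\begin{proof}
{\it Step 1. The bootstrap interval.}
Set
$$\Delta_n(\tau)=\|\zeta_n(0)-\bar\zeta(0)\|_*+\int_0^\tau\|v_n-\bar v\|_*\,d\tau'\,,$$
which dominates $\|\zeta_n(\tau)-\bar\zeta(\tau)\|_*$. By Lemma \ref{lem:emb}, $\Delta_n(0)\to0$.

Since $\Omega$ is smooth and connected, $|\kappa(f)-\kappa(g)|\lesssim\|\nabla f-\nabla g\|_{L^\infty}$. We can thus fix $\eps_0>0$ and $K$, depending only on $\bar\zeta$, such that $\KK(\zeta_n)\le K$ on any interval $[0,\tau)$ on which $\Delta_n<\eps_0$.

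Let $\tau_n\le\bar\tau$ be maximal such that $\zeta_n$ exists on $[0,\tau_n)$ and $\Delta_n<\eps_0$ there. On this interval, \eqref{bound} holds with a constant independent of $n$. Therefore
\begin{equation}\label{dom}
\|v_n\|_*+\|\bar v\|_*\le Cm\qquad\text{on }[0,\tau_n)\,.
\end{equation}
(When $\bar\delta=0$, $\bar v$ does not depend on $\tau$.) If $\tau_n<\bar\tau$, Proposition \ref{prop:loc} continues $\zeta_n$ beyond $\tau_n$, and maximality forces $\Delta_n(\tau_n)=\eps_0$.

\step{Step 2. Compactness.}
We claim that $\Delta_n(\tau_n)\to0$. It suffices to prove this along a subsequence of any given subsequence, so we may assume that $\tau_n\to\tau_*$. If $\tau_*=0$, the claim follows from \eqref{dom}. Otherwise, fix $\sigma\in(0,\tau_*)$.

On $[0,\sigma]$, the functions $\zeta_n$ and $v_n$ are bounded in $\|\cdot\|_{N,\alpha}$, and hence in $C^1(\overline\Omega)$. Their $\tau$-derivatives are uniformly bounded, by \eqref{main}. The Arzel\`a--Ascoli theorem gives a uniformly convergent subsequence, and Lemma \ref{lem:emb} improves this to convergence in $\|\cdot\|_*$, uniformly on $[0,\sigma]$.

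The weights $w_n$ converge in $C^1$, and $G_w(\zeta)$ contains $\nabla^2\zeta$ only through $w\nabla^2\zeta$. Thus $G_{w_n}(\zeta_n)$ converges uniformly. The limit of $\zeta_n$ therefore solves \eqref{main} with the parameter and the data of $\bar\zeta$. It equals $\bar\zeta$, by Proposition \ref{prop:loc} if $\bar\delta>0$, and trivially if $\bar\delta=0$.

Consequently, $\|v_n-\bar v\|_*\to0$ uniformly on $[0,\sigma]$, and $\Delta_n(\sigma)\to0$. By \eqref{dom},
$$\limsup_{n\to\infty}\Delta_n(\tau_n)\le C\int_\sigma^{\tau_*}m\,d\tau\,.$$
Since $m$ is integrable on $[0,1)$, letting $\sigma\uparrow\tau_*$ proves the claim.

\step{Step 3. Conclusion.}
The claim and Step 1 show that $\tau_n=\bar\tau$ for large $n$. The remaining assertions were obtained in Steps 1 and 2.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}
\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that no $\eps'$ works. Then there is a sequence of data with $\NN_N\le M$, converging uniformly to those of $\bar\eta$, for which the conclusion fails. By Lemma \ref{lem:exp}, Proposition \ref{prop:cont} applies with $\delta_n=\bar\delta=1$ and $\bar\tau=1$.

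For large $n$ the solutions are therefore global, and they are expanding by Lemma \ref{lem:exp}. Also $\zeta_n\to\bar\zeta$ in $C^1(\overline\Omega)$, uniformly on $[0,1)$. Finally, $\eta_t=\zeta+(1-\tau)v$ and $(1-\tau)m(\tau)\to0$ as $\tau\to1$. So \eqref{dom} and the convergence of $v_n$ on compact intervals show that the velocities converge in $C^1(\overline\Omega)$, uniformly in $t$. This is a contradiction. The estimate \eqref{rate} is part of Lemma \ref{lem:exp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The function $\bar\zeta=(1-\tau)x+\tau u_0$ solves \eqref{main} with $\delta=0$ and data $(w,x,u_0)$. By \eqref{free} and the continuity of $\kappa$, we have $\KK(\bar\zeta)<\infty$ on $[0,1)$. We apply Proposition \ref{prop:cont} with these fixed data and an arbitrary sequence $\delta_n\to0$, and then Lemma \ref{lem:exp}. Since $(1+t)\bar\zeta=x+tu_0$, the theorem follows.
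\end{proof}

\section{The threshold for affine solutions}\label{sec5}
\subsection{Proof of Theorem \ref{thm3}, parts (i) and (ii)}
If $\det A_1\ne0$, the affine solution is expanding and $|A(t)^{-1}|\lesssim(1+t)^{-1}$. Stability follows from Theorem \ref{thm1}. The same theorem shows that nearby affine solutions are expanding. Thus the condition $\det A_1\ne0$ is open, and it has full measure by Lemma \ref{lem:ode}(c).

If $\det A_1=0$, take a unit vector $\nu\in\ker A_1^T$. For every $\eps>0$, the map $\eta=A(t)x+\eps t\nu$ solves \eqref{lag}. By Lemma \ref{lem:ode}(a),
$$|A(t)^{-1}\eta-x|=\eps t\,|A(t)^{-1}\nu|\ge\frac{\eps t}{|A(t)^T\nu|}\ge\frac{\eps t}{|A(0)^T\nu|}\,,$$
so the affine solution is not stable. This proves (i).

By Lemma \ref{lem:ode}(a), $\det A_1=0$ implies $(d-1)(\gamma-1)>2$, which proves (ii). \qed

\subsection{Proof of Theorem \ref{thm3}, part (iii)}
The existence statement is contained in Lemma \ref{lem:ode}(a) and (b). Now let $A$ be any solution with $\det A_1=0$ which satisfies \eqref{horizon}, and fix a unit vector $\nu\in\ker A_1^T$. We shall give the gas a small momentum in the direction $\nu$, by a disturbance which never reaches the boundary.

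\step{Step 1. The perturbation.}
The sound speed of the affine solution is $\sqrt{\gamma wh}\le\sqrt{\gamma h}$. By \eqref{horizon}, we can choose $t_0>0$ so large that
$$R(t):=\frac14+\int_{t_0}^t\sqrt{\gamma h}\,|A^{-1}|\,ds<\frac12\qquad\text{for all }t\ge t_0\,.$$
Take a nonzero $\phi\ge0$ in $C_c^\infty(\{|x|<\frac14\})$. For $\eps>0$, let $\eta^\eps$ be the solution with the affine weight $w$ and with
$$\eta^\eps(t_0)=A(t_0)x\,,\qquad\eta^\eps_t(t_0)=A'(t_0)x+\eps\phi(x)\nu\,.$$

Equation \eqref{lag} is reversible. We apply Proposition \ref{prop:cont} to the solution $A(t_0-t)x$ on the interval $0\le t<t_0+1$. For small $\eps$, it shows that $\eta^\eps$ exists backward to $t=0$, and that $(\eta^\eps,\eta^\eps_t)|_{t=0}$ converges uniformly to the affine data as $\eps\to0$. By Proposition \ref{prop:en}, these data are bounded in every $C^k$. Hence they converge in $C^\infty$.

It remains to show that $\eta=\eta^\eps$ has finite forward lifespan $t_+$.

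\step{Step 2. The disturbance stays away from the boundary.}
We claim that
\begin{equation}\label{confine}
\eta(t,x)=A(t)x\qquad\text{for }R(t)\le|x|\le1\,,\quad t_0\le t<t_+\,.
\end{equation}
If not, let $t_1<t_+$ be the last time up to which \eqref{confine} holds. At time $t_1$, both $\eta$ and $\eta_t$ agree with the affine solution for $|x|\ge R(t_1)$. An embedding which agrees with $A(t_1)x$ on $\p B$ has image $A(t_1)\overline B$. Thus, for small $\sigma>0$, both Eulerian solutions are smooth and have positive density on the compact region
$$\mathcal R=\Big\{(t,A(t)x):\ t_1\le t\le t_1+\sigma\,,\ \ R(t)\le|x|\le\tfrac78-R(t)+R(t_1)\Big\}\,,$$
and they agree on its base.

In terms of the sound speed and the velocity, \eqref{euler} is a symmetric hyperbolic system on $\mathcal R$. The difference of the two solutions satisfies a homogeneous linear symmetric system whose principal part is evaluated at the affine solution. Relative to the affine flow, the lateral boundaries of $\mathcal R$ move inward with normal speed at least $R'/|A^{-1}|=\sqrt{\gamma h}$, which is not less than the sound speed. The local energy inequality therefore shows that the two solutions agree on $\mathcal R$.

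Following particle paths, and decreasing $\sigma$ if necessary, we get $\eta=A(t)x$ for $R(t)\le|x|\le\frac34$ and $t_1\le t\le t_1+\sigma$. For these times, define
$$\tilde\eta=A(t)x\ \text{ for }|x|\le\tfrac34\,,\qquad\tilde\eta=\eta\ \text{ for }|x|\ge\tfrac12\,.$$
The two definitions agree on the overlap, so $\tilde\eta$ is smooth and solves the equation in \eqref{lag}. It has the affine data at $t_1$, and it is an embedding for $t$ near $t_1$. By the uniqueness in Proposition \ref{prop:loc}, $\tilde\eta=A(t)x$ for such $t$. Thus \eqref{confine} holds beyond $t_1$, a contradiction.

\step{Step 3. The center of mass.}
Since $w^\alpha G_w(\eta)$ is the divergence of a field that vanishes on $\p B$, the vector $\int_Bw^\alpha\eta\,dx$ is a linear function of $t$. By symmetry $\int_Bw^\alpha x\,dx=0$, and so
$$\int_Bw^\alpha\,\nu\cdot\eta(t,x)\,dx=\eps\,(t-t_0)\int_Bw^\alpha\phi\,dx\,.$$
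On the other hand, \eqref{confine} shows that the gas occupies exactly the ellipsoid $A(t)B$. By Lemma \ref{lem:ode}(a),
$$\nu\cdot\eta(t,x)\le|A(t)^T\nu|\le|A(0)^T\nu|\,.$$
Comparing the last two displays, we conclude that
$$t_+\le t_0+\frac{|A(0)^T\nu|\int_Bw^\alpha\,dx}{\eps\int_Bw^\alpha\phi\,dx}<\infty\,.\eqno\square$$

\begin{remark}
By \eqref{confine}, the flow is exactly affine on $\frac12\le|x|\le1$ for $t_0\le t<t_+$. The breakdown therefore takes place in the interior of the gas, and it is not caused by a self-intersection of the vacuum boundary.
\end{remark}

\begin{thebibliography}{99}
\bibitem{CLS} D. Coutand, H. Lindblad, and S. Shkoller, A priori estimates for the free-boundary 3D compressible Euler equations in physical vacuum, {\it Comm. Math. Phys.} {\bf 296} (2010), 559--587.
\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, {\it Arch. Ration. Mech. Anal.} {\bf 206} (2012), 515--616.
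\bibitem{DHL} M. M. Disconzi, Z. Hu, and C. Luo, On a class of global solutions to 3D free-boundary relativistic Euler equations with a physical vacuum boundary, arXiv:2601.15010.
\bibitem{Gr} M. Grassin, Global smooth solutions to Euler equations for a perfect gas, {\it Indiana Univ. Math. J.} {\bf 47} (1998), 1397--1432.
\bibitem{HJ} M. Had\v{z}i\'c and J. Jang, Expanding large global solutions of the equations of compressible fluid mechanics, {\it Invent. Math.} {\bf 214} (2018), 1205--1266.
\bibitem{IT} M. Ifrim and D. Tataru, The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach, {\it Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} {\bf 41} (2024), 405--495. Theorem numbers refer to arXiv:2007.05668.
\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, {\it Comm. Pure Appl. Math.} {\bf 68} (2015), 61--111.
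\bibitem{Ku} A. Kufner, {\it Weighted Sobolev Spaces}, Wiley, 1985.
\bibitem{Maz} V. Maz'ya, {\it Sobolev Spaces}, 2nd ed., Springer, 2011.
\bibitem{PHJ} S. Parmeshwar, M. Had\v{z}i\'c, and J. Jang, Global expanding solutions of compressible Euler equations with small initial densities, {\it Quart. Appl. Math.} {\bf 79} (2021), 273--334.
\bibitem{RHJ} C. Rickard, M. Had\v{z}i\'c, and J. Jang, Global existence of the nonisentropic compressible Euler equations with vacuum boundary surrounding a variable entropy state, {\it Nonlinearity} {\bf 34} (2021), 33--91.
\bibitem{Se} D. Serre, Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible, {\it Ann. Inst. Fourier} {\bf 47} (1997), 139--153.
\bibitem{SS} S. Shkoller and T. C. Sideris, Global existence of near-affine solutions to the compressible Euler equations, {\it Arch. Ration. Mech. Anal.} {\bf 234} (2019), 115--180.
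\bibitem{Si85} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, {\it Comm. Math. Phys.} {\bf 101} (1985), 475--485.
\bibitem{Si17} T. C. Sideris, Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum, {\it Arch. Ration. Mech. Anal.} {\bf 225} (2017), 141--176.
\end{thebibliography}

\end{document}
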